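\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\HC}{\mathcal{H}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Gcd}{Gcd}
\DeclareMathOperator{\pd}{pd}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}
\title[Homology in a quasi-isometry class]{Homology and Characteristic Numbers in a Single Quasi-Isometry Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\ge 5$ we construct a single quasi-isometry class of groups, with finite classifying spaces of dimension at most $n+1$, in which the homology groups of every finite connected $n$-dimensional complex occur. For each $n\ge 4$ we construct closed aspherical $n$-manifolds which represent all oriented PL bordism classes and whose universal coverings are all bi-Lipschitz homeomorphic. In particular, the vanishing of the signature is not a quasi-isometry invariant of aspherical manifolds. In the positive direction, the Gorenstein cohomological dimension is monotone under uniform embeddings, with no finiteness assumption.
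\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

How much of the homology of a group is determined by its quasi-isometry class? For nilpotent groups a great deal is. Shalom~\cite{Sha} proved that their Betti numbers are quasi-isometry invariants, and Sauer~\cite{Sau} proved the same for their real cohomology rings. For arbitrary groups Sauer showed that $\cd_R(\Lambda)\le\cd_R(\Gamma)$ whenever $\Lambda$ embeds uniformly into $\Gamma$ and $\cd_R(\Lambda)$ is finite. So, among groups of finite dimension, the quasi-isometry class bounds the degrees in which homology can occur. Our first theorem says that in general it imposes nothing else on the homology groups.

\begin{thm}\label{thm:homology}
For every $n\ge 5$ there is a finitely generated group $\Gamma_n$ with the following property. For every finite connected CW-complex $K$ of dimension at most $n$ there is a group $\Gamma$ such that
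\begin{enumerate}[(i)]
\item $\Gamma$ is quasi-isometric to $\Gamma_n$,
\item $\Gamma$ has a finite classifying space of dimension at most $n+1$,
\item $H_i(\Gamma;\ZZ)\cong H_i(K;\ZZ)$ for all $i$.
\end{enumerate}
\end{thm}

By Sauer's theorem all these groups have the same cohomological dimension. It is at least $n$, so (ii) is within one of the optimum.

\begin{cor}
Any two finite sequences of finitely generated abelian groups are the homology groups, in positive degrees, of two quasi-isometric groups with finite classifying spaces.
\end{cor}

Without (i), theorem~\ref{thm:homology} is contained in the finite versions of the Kan--Thurston theorem, for which see~\cite{Lea}. Unlike those, it does not prescribe cup products. The closest earlier result is due to Whyte~\cite{Why}, who used free products to show that the sign of the Euler characteristic is not a quasi-isometry invariant. The new point is that one class serves for all $K$, although the orders of their torsion subgroups are unbounded.

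For closed aspherical manifolds one might expect more rigidity. By Hirzebruch's proportionality principle, compact quotients of a symmetric space have proportional Pontryagin numbers. The Singer conjecture, together with the quasi-isometry invariance of the vanishing of $L^2$-Betti numbers, implies that the vanishing of the Euler characteristic is a quasi-isometry invariant of such manifolds; a proof of the conjecture in dimension four is given in the preprint~\cite{OAI}. The Pontryagin numbers behave in the opposite way.

\begin{thm}\label{thm:bordism}
For every $n\ge 4$ there is a closed aspherical PL $n$-manifold $M_n$ such that every closed oriented PL $n$-manifold is oriented bordant to a closed aspherical manifold whose universal covering is bi-Lipschitz homeomorphic to that of $M_n$.
\end{thm}

\begin{cor}
In every dimension $4k\ge4$, every integer is the signature of a closed aspherical manifold whose fundamental group lies in one fixed quasi-isometry class. The vanishing of a non-zero rational linear combination of Pontryagin numbers is never a quasi-isometry invariant of closed oriented aspherical $4k$-manifolds.
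\end{cor}

Davis and Januszkiewicz~\cite{DJ} proved that every bordism class contains an aspherical manifold. We combine their hyperbolization with the flexibility of surfaces with boundary, which Behrstock and Neumann~\cite{BN} used to show that all closed non-geometric graph manifolds have quasi-isometric fundamental groups.

Finally we give an unconditional form of Sauer's inequality. The \textbf{Gorenstein cohomological dimension} $\Gcd_R(\Gamma)$ is the Gorenstein projective dimension of the trivial $R\Gamma$-module $R$. It equals $\cd_R(\Gamma)$ whenever the latter is finite.

\begin{thm}\label{thm:gorenstein}
Let $R$ be $\ZZ$ or a field. If a countable group $\Lambda$ embeds uniformly into a countable group $\Gamma$, then $\Gcd_R(\Lambda)\le\Gcd_R(\Gamma)$. In particular, $\Gcd_R$ is a quasi-isometry invariant.
\end{thm}

This is a short application of Sauer's induction functor; see also Li~\cite{Li}. Margolis~\cite{Mar} proved the corresponding statement for his coarse cohomological dimension.

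These results concern the question with which~\cite{Sau} begins. They fall short of the two deepest problems discussed there, the classification of nilpotent groups up to quasi-isometry and Gromov's question on the quasi-isometry invariance of Novikov--Shubin invariants of non-amenable groups. We prove nothing about either.

\section{Quasi-Isometries of Graphs of Spaces}\label{sec:graphs}

Compact polyhedra and surfaces carry piecewise Riemannian path metrics, which we lift to all coverings.

\subsection{Bijections of bounded displacement}

A \textbf{net} in a metric space $Z$ is a set $S$ with a map $S\to Z$ such that, for some $r$ and $N$, the preimage of every ball of radius $r$ has between $1$ and $N$ elements. The following is a form of Whyte's theorem~\cite{Why} that a quasi-isometry between non-amenable uniformly discrete spaces of bounded geometry lies at bounded distance from a bijection.

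\begin{lem}\label{lem:whyte}
Let $Z$ be the hyperbolic plane, or the universal covering of a compact polyhedron with non-amenable fundamental group. Between any two nets in $Z$ there is a bijection which moves points by a bounded distance.
\end{lem}

Composing with a transposition, we may prescribe the image of one point. In the plane such bijections extend to homeomorphisms.

\begin{lem}\label{lem:discs}
Let $S,S'\subset\HH^2$ be uniformly discrete, and let $\sigma:S\to S'$ be a bijection of bounded displacement. For all sufficiently small $\epsilon>0$ the following holds. Given for each $s\in S$ an orientation-preserving isometry from the $\epsilon$-disc about $s$ to the $\epsilon$-disc about $\sigma(s)$, there is an orientation-preserving bi-Lipschitz homeomorphism of $\HH^2$ extending all of them.
\end{lem}

\begin{proof}
Let both sets be $4\delta$-separated. The open disc of radius $2\delta$ about $s\in S$ contains at most one point of $S'$. So of two antipodal points on the circle of radius $\delta$ about $s$, at least one has distance $\ge\delta$ from $S\cup S'$. Call it $s''$. By factoring $\sigma$ through $s\mapsto s''$, we may assume that $S$ and $S'$ are disjoint and that their union is $\delta$-separated.

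Let $D$ bound the displacement, and let $\epsilon\le\delta/20$. Join $s$ to $\sigma(s)$ by a geodesic, making a detour along the circle of radius $\delta/3$ about each other point of $S\cup S'$ whose disc it enters. These paths have uniformly bounded length and stay within $D+\delta$ of their initial points.

Slide the $\epsilon$-disc about $s$ along its path in a bounded number of steps of length at most $\epsilon$. Each step is realized by a homeomorphism which is an isometry on the disc, is supported in the concentric disc of radius $4\epsilon$, and has a uniformly bounded bi-Lipschitz constant. The composite fixes the $\epsilon$-discs about all other points of $S\cup S'$.

Partition $S$ into finitely many $(2D+4\delta)$-separated classes. Within one class these homeomorphisms have disjoint supports, so together they define a bi-Lipschitz homeomorphism. Compose over the classes. Finally, twists in the annuli of radii $\epsilon$ and $2\epsilon$, through angles at most $\pi$, produce the prescribed isometries.
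\end{proof}

\subsection{Surfaces with labelled boundary}

Fix a closed oriented hyperbolic surface $\Sigma$ and a finite non-empty set $J$. A \textbf{labelled surface} is obtained from $\Sigma$ by removing the interiors of finitely many disjoint closed discs and labelling the boundary circles by elements of $J$, in such a way that every label occurs. We choose a metric in which each boundary circle has length one, and mark a point on each circle. The boundary lines of the universal covering inherit labels, orientations and marked points.

\begin{lem}\label{lem:surface}
Let $P,P'$ be labelled surfaces. There is a constant $L$ with the following property. Let $x\in\widetilde P$ and $x'\in\widetilde P'$ be marked points on lines with the same label. Then there is an orientation-preserving $L$-bi-Lipschitz homeomorphism $\widetilde P\to\widetilde P'$ which sends $x$ to $x'$, preserves labels and marked points, and is an isometry on each boundary line.
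\end{lem}

\begin{proof}
There are finitely many orbits of pairs $(x,x')$ under $\pi_1P\times\pi_1P'$, so it suffices to treat one pair. Let $S,S'\subset\HH^2=\widetilde\Sigma$ be the preimages of the centers of the removed discs. For each label, the points of $S$ with that label form a net, and so do those of $S'$. Lemma~\ref{lem:whyte} gives a label-preserving bijection $\sigma:S\to S'$ of bounded displacement. We choose it to match the centers belonging to $x$ and $x'$.

Up to bi-Lipschitz homeomorphisms of $P$ and $P'$ which have constant speed on the boundary, we may take all removed discs to be round of the same arbitrarily small radius $\epsilon$. Apply lemma~\ref{lem:discs} to the isometries which match the marked points. The resulting homeomorphism restricts to the complements of the discs, and there it is bi-Lipschitz for the path metrics. These complements cover $P$ and $P'$. The lift to the universal coverings which sends $x$ to $x'$ is the required map.
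\end{proof}

\subsection{Gluing}

A \textbf{graph of spaces} is built over a finite connected graph from compact connected polyhedra, one for each vertex and one for each edge. For each edge space $E$, the cylinder $E\times[0,1]$ is attached to the adjacent vertex spaces by Lipschitz maps which are injective on fundamental groups. The universal covering consists of universal coverings of the vertex spaces and cylinders, arranged along the Bass--Serre tree. We call these vertex spaces and cylinders too. If all vertex and edge spaces are aspherical, so is the total space.

\begin{defi}\label{def:extension}
Let $X,X'$ be graphs of spaces. Consider a non-empty family of isometries of the form $f\times\mathrm{id}$ from cylinders of $\widetilde X$ to cylinders of $\widetilde X'$, called \textbf{admissible}. The family has the \textbf{extension property} if there is a constant $L$ such that the following holds. Let $c\to c'$ be admissible, and let $V,V'$ be the vertex spaces at corresponding ends of $c,c'$. Then there are
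\begin{enumerate}[(i)]
\item an $(L,L)$-quasi-isometry $F:V\to V'$,
\item a bijection from the cylinders adjacent to $V$ to those adjacent to $V'$, sending $c$ to $c'$,
\item admissible isometries between corresponding cylinders, including the given one, which on the ends attached to $V$ agree with $F$ up to distance $L$.
\end{enumerate}
\end{defi}

The next lemma is the usual induction over the tree, as in~\cite{BN}.

\begin{lem}\label{lem:glue}
If there is a family with the extension property, then $\widetilde X$ and $\widetilde X'$ are quasi-isometric. If the maps $F$ can be taken to be $L$-bi-Lipschitz homeomorphisms and the agreement in (iii) to be exact, then $\widetilde X$ and $\widetilde X'$ are bi-Lipschitz homeomorphic.
\end{lem}

\begin{proof}
Start with one admissible isometry and work outwards in the tree. Each new vertex space is entered through exactly one cylinder, so the extension property applies. We obtain an isomorphism of the trees and maps between all corresponding pieces, which define a map $\Phi:\widetilde X\to\widetilde X'$.

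A path of length at most $1/2$ lies in one cylinder or in the $1/2$-neighborhood of one vertex space. This neighborhood retracts onto the vertex space by a uniformly Lipschitz map. Hence $\Phi$ sends the endpoints of the path to points at uniformly bounded distance, and so $\Phi$ is coarsely Lipschitz. The same holds for the map assembled from quasi-inverses, and both composites are at bounded distance from the identity.

Under the stronger hypothesis, $\Phi$ is a homeomorphism which changes lengths of paths by a bounded factor.
\end{proof}

\section{Quasi-Isometry and Homology Groups}\label{sec:homology}

In this section we prove theorem~\ref{thm:homology}. We construct aspherical substitutes for spheres and Moore spaces, in finitely many families. Each family contains an acyclic space and lies in one quasi-isometry class.

\subsection{The building blocks}

Let $A$ be the presentation complex of Higman's group
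\[\langle a_1,\dots,a_4\mid a_{i+1}a_ia_{i+1}^{-1}=a_i^2,\ i\in\ZZ/4\rangle .\]
It is an acyclic aspherical $2$-complex~\cite{DV}, and $\pi_1A$ contains a non-abelian free group. Fix a base point $*\in A$ and a loop $\lambda:S^1\to A$ representing an element of infinite order.

Leary's theorem~\cite{Lea} assigns to a finite simplicial complex $K$ a finite locally CAT(0) cubical complex $T(K)$, together with a homology isomorphism $T(K)\to K$. The assignment is natural for inclusions and takes subcomplexes to totally geodesic subcomplexes. Moreover $\dim T(K)\le\max\{\dim K,3\}$. For $k\ge2$ put
\[B_k=T(\partial\Delta^k)\subset C_k=T(\Delta^k).\]
Both spaces are connected and aspherical, and the inclusion is injective on fundamental groups. The space $C_k$ is acyclic, and $B_k$ has the homology of $S^{k-1}$.

\begin{defi}
For $m\ge1$ we define the following graphs of spaces. In each case the graph is a star, and $S^1$ is the unit circle in $\mathbb C$.
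\begin{enumerate}[(i)]
\item For $k\ge2$, the space $Z_{k,m}$ has central vertex space $B_k\times A$. To it we join $m$ copies of $C_k$, each by an edge space $B_k$ included as $B_k\times\{*\}$.
\item The space $Y_{1,m}$ has central vertex space $S^1\times A$. To it we join one copy of $A$ by an edge space $S^1$, with attaching maps $z\mapsto(z^m,*)$ and $\lambda$.
\item For $k\ge2$, the space $Y_{k,m}$ has central vertex space $B_k\times S^1\times A$. To it we join $C_k\times S^1$ by an edge space $B_k\times S^1$, with attaching maps $(b,z)\mapsto(b,z^m,*)$ and the inclusion. We also join a copy of $A$ by an edge space $S^1$, with attaching maps $z\mapsto(b_0,z,*)$ and $\lambda$, where $b_0\in B_k$ is a base point.
\end{enumerate}
\end{defi}

All these spaces are aspherical.

\begin{lem}\label{lem:homology}
The reduced homology of $Z_{k,m}$ is $\ZZ^{m-1}$, and that of $Y_{k,m}$ is $\ZZ/m$. Both are concentrated in degree $k$.
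\end{lem}

\begin{proof}
In each case we use the exact sequence of the pair formed by the whole space and its central vertex space $V$. Since $A$ is acyclic, the factor $A$ does not affect the homology of $V$.

For $Z_{k,m}$ the relative homology is $\ZZ^m$ in degree $k$. Each basis element has boundary the generator $[B_k]$ of $\widetilde H_*(V)$. For $Y_{1,m}$ the relative homology is $\ZZ$ in degree $2$, and its generator has boundary $m[S^1]$.

For $Y_{k,m}$ with $k\ge2$, the group $\widetilde H_*(V)$ is free on the classes $[S^1]$, $[B_k]$ and $[B_k]\times[S^1]$, the last of which has degree $k$. The pair $(A,S^1)$ contributes one relative generator, with boundary $[S^1]$. The pair $(C_k,B_k)\times S^1$ contributes two, with boundaries $[B_k]$ and $m[B_k]\times[S^1]$. So the boundary map is injective, and its cokernel is $\ZZ/m$ in degree $k$.
\end{proof}

\begin{lem}\label{lem:families}
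For fixed $k$, the quasi-isometry classes of $\pi_1Z_{k,m}$ and of $\pi_1Y_{k,m}$ do not depend on $m$.
\end{lem}

\begin{proof}
We compare the parameters $m$ and $m'$ by lemma~\ref{lem:glue}. Let $O\subset\widetilde A$ be the preimage of $*$. By lemma~\ref{lem:whyte}, for all $j\le m$ and $j'\le m'$ there is a bijection
\begin{equation}\label{eq:bijection}
O\times\{1,\dots,m\}\longrightarrow O\times\{1,\dots,m'\}
\end{equation}
of bounded displacement which sends $(o,j)$ to $(o,j')$, where $o$ is a fixed point of $O$. There are finitely many pairs $(j,j')$. Composing with deck transformations, we therefore get the following. Any prescribed pair of elements of the two sets is matched by a bijection which is at distance at most $D$ from a deck transformation of $\widetilde A$, and $D$ is independent of the pair.

\smallskip
\emph{The spaces $Z_{k,m}$.} Each cylinder is identified with $\widetilde B_k\times[0,1]$, uniquely up to a deck transformation. Call the resulting isometries admissible. They extend over a vertex space $\widetilde C_k$ as deck transformations, and these are admissible on all adjacent cylinders.

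A central vertex space is $\widetilde B_k\times\widetilde A$. It has $m$ cylinders attached along $\widetilde B_k\times\{a\}$ for each $a\in O$. For $F$ take the product of the given deck transformation of $\widetilde B_k$ with a suitable deck transformation of $\widetilde A$, and match the cylinders by~\eqref{eq:bijection}. The error in definition~\ref{def:extension}(iii) is at most $D$.

\smallskip
\emph{The spaces $Y_{1,m}$.} Give the edge circle length one and the circle in the central vertex space length $1/m$. Each cylinder is identified with $\RR\times[0,1]$ up to an integer translation, and we call the resulting isometries admissible. They extend over the outer vertex spaces $\widetilde A$ as deck transformations.

A central vertex space is $\RR\times\widetilde A$, with $m$ cylinders attached isometrically along $\RR\times\{a\}$ for each $a\in O$. The given admissible isometry determines a translation of $\RR$. For $F$ take its product with a suitable deck transformation of $\widetilde A$, and match the cylinders by~\eqref{eq:bijection}. On each matched pair there is an admissible isometry within distance one of this translation. So the error is at most $D+1$.

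\smallskip
\emph{The spaces $Y_{k,m}$ for $k\ge2$.} Give length one to the circle in the central vertex space and to the edge circle leading to $A$. Give length $m$ to the circle in $C_k\times S^1$ and in the edge space $B_k\times S^1$. The cylinders are of two kinds, $\widetilde B_k\times\RR\times[0,1]$ and $\RR\times[0,1]$. For the first kind, call admissible all products of a deck transformation of $\widetilde B_k$ with an integer translation of $\RR$. For the second kind, call admissible the integer translations.

Admissible isometries of the second kind extend over $\widetilde A$ as before. One of the first kind extends over $\widetilde C_k\times\RR$ as the product of a deck transformation of $\widetilde C_k$ with the same translation. This extension is admissible on all adjacent cylinders.

A central vertex space is $\widetilde B_k\times\RR\times\widetilde A$. It has $m$ cylinders of the first kind along each $\widetilde B_k\times\RR\times\{a\}$ with $a\in O$. It has one cylinder of the second kind along each line $\{b\}\times\RR\times\{a\}$ with $b$ over $b_0$ and $a\in O$. Whichever kind we enter through, we can take for $F$ a product of a deck transformation of $\widetilde B_k$, an integer translation and a deck transformation of $\widetilde A$. Then $F$ matches the cylinders of the second kind exactly. Those of the first kind are matched by~\eqref{eq:bijection}, with error at most $D$.
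\end{proof}

\subsection{Proof of theorem~\ref{thm:homology}}

Let $K$ be a finite connected complex of dimension at most $n$, with Betti numbers $b_k$. The group $H_n(K)$ is free. For $1\le k\le n-1$ write the torsion subgroup of $H_k(K)$ as $\bigoplus_{i=1}^{r_k}\ZZ/m_{k,i}$. By allowing $m_{k,i}=1$ we arrange that $r_k\ge1$. Put
\[X=\bigvee_{b_1}S^1\ \vee\ \bigvee_{k=2}^nZ_{k,b_k+1}\ \vee\ \bigvee_{k=1}^{n-1}\bigvee_{i=1}^{r_k}Y_{k,m_{k,i}},\qquad\Gamma=\pi_1X .\]
Then $X$ is a finite aspherical complex, and by lemma~\ref{lem:homology} it has the homology groups of $K$. We have $\dim B_k\le\max\{k-1,3\}$, $\dim Z_{k,m}\le\dim B_k+2$, $\dim Y_{k,m}\le\dim B_k+3$ for $k\ge 2$, and $\dim Y_{1,m}=3$. Since $n\ge5$, it follows that $\dim X\le n+1$.

We now use the following theorem of Papasoglu and Whyte~\cite{PW}. Suppose that two finitely generated groups with infinitely many ends are fundamental groups of finite graphs of groups with finite edge groups. If the sets of quasi-isometry classes of their vertex groups agree, regardless of multiplicity, then the two groups are quasi-isometric.

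The group $\Gamma$ has such a decomposition, with trivial edge groups and with a loop for each circle of the wedge. Its vertex groups are the fundamental groups of the spaces $Z_{k,b_k+1}$ and $Y_{k,m_{k,i}}$. By lemma~\ref{lem:families}, the set of their quasi-isometry classes depends only on $n$. So we may take for $\Gamma_n$ the group obtained when $K$ is a point.\qed

\section{Quasi-Isometry and Characteristic Numbers}\label{sec:bordism}

All manifolds in this section are PL and oriented, and $n\ge4$. Put $U=T^{n-2}\times D^2$, so that $\partial U=T^{n-1}$.

\subsection{Aspherical pieces with torus boundary}

We use Gromov's hyperbolization $\HC$, as developed in~\cite{DJ}. It replaces each simplex of a finite simplicial complex $K$ by a compact connected orientable manifold of the same dimension, compatibly with faces. Vertices are replaced by points and edges by arcs. The result $\HC(K)$ is a locally CAT(0) piecewise Euclidean complex, in which subcomplexes of $K$ give totally geodesic subcomplexes. Links are preserved up to PL homeomorphism, and oriented manifolds go to oriented manifolds.

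The next lemma is the relative hyperbolization of Davis, Januszkiewicz and Weinberger~\cite{DJW}, together with the bordism argument of~\cite{DJ}. We recall the proof.

\begin{lem}\label{lem:pieces}
For every closed connected $n$-manifold $N$ there is a compact connected aspherical $n$-manifold $W$ with boundary $T^{n-1}$ such that $\pi_1\partial W\to\pi_1W$ is injective and $W\cup(-U)$ is bordant to $N$.
\end{lem}

\begin{proof}
Let $V=N\# U$, the connected sum being taken in the interior. Let $K$ be a triangulation of the space obtained by attaching a cone with vertex $v$ to $\partial V$. Define $W$ by removing a small open conical neighborhood of $v$ from $\HC(K)$.

Regard $\HC(K)$ as a complex of groups with local group $\pi_1T^{n-1}$ at $v$ and trivial local groups elsewhere, where the local development at $v$ is the cone over the universal covering of the link. A covering of a CAT(1) link is CAT(1), so this complex of groups is non-positively curved. By~\cite[III.$\mathcal C$.4.17]{BH} it is developable, and its universal development is contractible. Its fundamental group is $\pi_1W$, so $\pi_1T^{n-1}$ injects. The development is $\widetilde W$ with a cone attached to each boundary component. These components are contractible, and hence so is $\widetilde W$.

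Now hyperbolize the cone $u*K$. Away from the arc $\HC(u*v)$, the result is an oriented $(n+1)$-manifold with boundary. The link of $u$ is $K$, and the arc has normal link $T^{n-1}$. Removing a regular neighborhood of the arc leaves a compact manifold with boundary $W\cup(T^{n-1}\times[0,1])\cup(-V)$. So $W$ and $V$ are bordant relative to their boundary. Therefore $W\cup(-U)$ is bordant to $V\cup(-U)=N\#(T^{n-2}\times S^2)$, and this is bordant to $N$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:bordism}}

The oriented PL bordism group $\Omega_n$ is finitely generated. Choose a finite non-empty family $(N_j)_{j\in J}$ of closed connected manifolds whose classes form a generating set closed under change of sign. We arrange that $J$ has an involution without fixed points which changes the sign of the class. Then $\sum_j[N_j]=0$, so every element of $\Omega_n$ has the form $\sum_jm_j[N_j]$ with all $m_j\ge1$. Let $W_j$ be the manifold which lemma~\ref{lem:pieces} associates to $N_j$.

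Given $\mathbf m=(m_j)$ with all $m_j\ge1$, let $P$ be a labelled surface with $m_j$ boundary circles of label $j$. The marked points and orientations identify each boundary component of $T^{n-2}\times P$ with $T^{n-1}=\RR^{n-1}/\ZZ^{n-1}$. Join a copy of $W_j$ by a cylinder to each component of label $j$, and call the resulting closed oriented manifold $M(\mathbf m)$. It is a graph of aspherical spaces, hence aspherical.

The manifold $M(\mathbf m)$ arises from $T^{n-2}\times\Sigma$ by replacing disjoint copies of $U$ with copies of the $W_j$. For manifolds $Q_1,Q_2,Q_3$ with a common boundary one has
\[[Q_1\cup(-Q_3)]=[Q_1\cup(-Q_2)]+[Q_2\cup(-Q_3)]\quad\text{in }\Omega_n .\]
So each replacement adds $[W_j\cup(-U)]=[N_j]$ to the bordism class. As $T^{n-2}\times\Sigma$ bounds, we get
\[[M(\mathbf m)]=\sum_jm_j[N_j].\]
Thus every bordism class occurs.

It remains to compare the universal coverings of $M(\mathbf m)$ and $M(\mathbf m')$. Each cylinder has a label and is identified with $\RR^{n-1}\times[0,1]$ up to translation by $\ZZ^{n-1}$. Call the resulting isometries between cylinders of the same label admissible.

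An admissible isometry extends over a vertex space $\widetilde W_j$ as a deck transformation, and this is admissible on all adjacent cylinders. Over a vertex space $\RR^{n-2}\times\widetilde P$ it extends as the product of an integer translation of $\RR^{n-2}$ with a homeomorphism $\widetilde P\to\widetilde P'$ from lemma~\ref{lem:surface}. The bi-Lipschitz constant is uniform. The extension is admissible on every boundary component, because it preserves labels, orientations and marked points and is isometric there.

By lemma~\ref{lem:glue} the two universal coverings are bi-Lipschitz homeomorphic. So we may take $M_n=M(1,\dots,1)$.\qed

\section{Uniform Embeddings and Gorenstein Dimension}\label{sec:gorenstein}

Let $R$ be $\ZZ$ or a field. A \textbf{characteristic module} for a group $\Gamma$ is an $R\Gamma$-module $M$ which is free over $R$, has finite projective dimension over $R\Gamma$, and admits an $R$-split $R\Gamma$-monomorphism $R\to M$. The dimension $\Gcd_R(\Gamma)$ is finite if and only if a characteristic module exists, and then $\Gcd_R(\Gamma)=\pd_{R\Gamma}M$ for every characteristic module $M$. See~\cite{BDT} for $R=\ZZ$ and~\cite{ET} for coefficient rings of finite global dimension.

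\begin{proof}[Proof of theorem~\ref{thm:gorenstein}]
We may assume that $d=\Gcd_R(\Gamma)$ is finite. Let $M$ be a characteristic module for $\Gamma$.

By~\cite[theorem 2.2]{Sau} there is a locally compact space $X$ with commuting free actions of $\Gamma$ and $\Lambda$, a compact open fundamental domain $X_\Gamma$ for $\Gamma$, and a closed and open fundamental domain $X_\Lambda$ for $\Lambda$. It is constructed as a space of maps between countable sets with the topology of pointwise convergence, so it is totally disconnected and second countable.

Write $C_c(\,\cdot\,)$ for the locally constant $R$-valued functions of compact support. The $R$-modules $C_c(X_\Gamma)$ and $C_c(X_\Lambda)$ are free, since each is the union of a sequence of finitely generated free modules with split inclusions. Hence
\[C_c(X)\cong R\Gamma\otimes_RC_c(X_\Gamma)\cong R\Lambda\otimes_RC_c(X_\Lambda)\]
is free over $R\Gamma$ and free over $R\Lambda$. The induction functor $I=C_c(X)\otimes_{R\Gamma}(\,\cdot\,)$ is therefore exact, and it takes projective $R\Gamma$-modules to projective $R\Lambda$-modules. So $\pd_{R\Lambda}I(M)\le d$.

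On the underlying $R$-modules, $I$ is the tensor product with $C_c(X_\Gamma)$. Thus $I(M)$ is free over $R$, and $I(R)\to I(M)$ is $R$-split. Finally, $I(R)$ is the module of locally constant functions on the compact space $\Gamma\backslash X$. The constant functions form a trivial $R\Lambda$-submodule, and evaluation at a point splits it off over $R$. So $I(M)$ is a characteristic module for $\Lambda$, and $\Gcd_R(\Lambda)\le d$.
\end{proof}

\end{document}
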